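# Max Norm Estimates for Random Gaussian Beam Superpositions and the Vlasov–Poisson Limit of Pure States

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the semiclassical limit of the three-dimensional Schrödinger–Poisson equation, with attractive or repulsive Coulomb force. Convergence to the Vlasov–Poisson equation has been known since 1993 for mixed states, under hypotheses that exclude a single wave function. We prove it for a single wave function whose initial value is a Gaussian beam superposition with random phases. The limit can be any smooth compactly supported solution, the time interval is arbitrary, and the force is not regularized. Outside a set of phases of probability $\exp(-\varepsilon^{-c})$, the Wigner transform converges at the rate $O(\varepsilon)$ in a negative Sobolev norm, and the force converges at the optimal rate $O(\varepsilon)$ in $L^2$. In max norm, the wave function is bounded by an arbitrarily small negative power of $\varepsilon$, and both the potential and the force converge.

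## 1. Introduction

We study the Schrödinger–Poisson equation in the semiclassical regime,

$$
i\varepsilon u_t=-\frac{\varepsilon^2}{2}\Delta u+Vu,\qquad V=K*|u|^2,\qquad u(0,y)=u_0(y), \tag{1.1}
$$

for $(t,y)\in[0,T]\times\mathbb R^3$, and its classical counterpart, the Vlasov–Poisson equation,

$$
f_t+v\cdot\nabla_xf-\nabla\bar V\cdot\nabla_vf=0,\qquad \bar V=K*\bar\rho,\qquad \bar\rho=\int f\,dv,\qquad f(0)=f_0. \tag{1.2}
$$

Here $K(y)=\pm1/(4\pi|y|)$ is the Coulomb or Newton kernel, $\varepsilon\ll1$ is the scaled Planck constant, and $f(t,x,v)$ is a density on phase space. Formally, the Wigner transform of $u$ tends to a solution of (1.2) as $\varepsilon\to0$. The obstacle to a proof is that $|u|^2$ oscillates, and may concentrate, on the scale $\varepsilon$, while the force $\nabla K$ is singular.

Gaussian beams [21] give a natural way to represent a phase space density by one wave function. One places a beam at each point $z_j$ of a grid of size $h$ in phase space and sets

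$$
u_0=\sum_j e^{i\vartheta_j}\,h^3\sqrt{f_0(z_j)}\;\varphi_{z_j}, \tag{1.3}
$$

where $\varphi_z$ is a Gaussian of width $\sqrt\varepsilon$ and the $\vartheta_j$ are independent random phases. Widrow and Kaiser [23] proposed solving (1.1) with random phase superpositions as a way to simulate collisionless matter. The same correspondence underlies wave models of dark matter. Computations indicate that the potential converges although the density keeps fluctuations of order one [17]. For Gaussian beam schemes for (1.1), see [8].

Rigorous results on the limit go back to Lions and Paul [13] and Markowich and Mauser [15]. They treated the Coulomb case for *mixed* states $\gamma$ with $\operatorname{Tr}\gamma^2=O(\varepsilon^3)$. Rates for mixed states were obtained later; see [9, 10, 3]. A *pure* state, that is, a solution of (1.1), has $\operatorname{Tr}\gamma^2\sim1$ and is not covered. For pure states the limit is known for regular kernels [13] and in one dimension [25]. In three dimensions it is known when the limit is monokinetic, as long as the corresponding Euler–Poisson solution stays smooth [24, 7]. To our knowledge it has remained open whether the three-dimensional equation (1.2) can be derived from pure states when several velocities are present at the same point.

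We show that it can, for every smooth compactly supported $f_0\ge0$, every $T$ and both signs of $K$. By Theorem 6.1, with overwhelming probability the solution with data (1.3) satisfies

$$
\|W[u\otimes\bar u]-f\|_{H^{-4}}+\|\nabla V-\nabla\bar V\|_{L^2}\le C\varepsilon\qquad\text{on }[0,T],
$$

where $W$ is the Wigner transform. The rate for the force is optimal. In max norm, up to arbitrarily small powers of $\varepsilon$, the wave function is $O(1)$, the error in the potential is $O(\varepsilon)$, and the error in the force is $O(\varepsilon^{1/2})$. We do not expect the last rate to be sharp. The theorem concerns typical phases, just as mean field limits such as [12] concern typical particle configurations. It does not cover arbitrary pure states, nor monokinetic data beyond caustics.

The method is adapted from Liu, Runborg and Tanushev [14]. They obtain max norm estimates for linear equations by inserting a beam superposition of very high order. Its distance to the exact solution is bounded by an energy estimate and a Sobolev inequality, whose loss the high order absorbs. The remaining terms are explicit and are estimated pointwise, using the cancellation of odd terms. We take the same two steps. Here the order counts short range interactions between beams, and the cancellation is that an odd function of $u_0$ has mean zero.

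The long range part of the potential cannot be expanded in this way. We put it into the linear propagator, as is done with random averaging operators [5]. Since it depends on all the phases, we need estimates that hold simultaneously for a whole class of potentials. These come from a representation of the propagator as an average over random kicks (Lemma 6.3). It is related to Poisson process representations of the Schrödinger equation [16], to randomized product formulas [1] and to Maurey's empirical method [19]. Multilinear expansions in random data are familiar from wave turbulence [4]. Our comparison of the averaged state with $f$ follows the weak–strong arguments of [10, 3].

Section 2 contains notation and assumptions. The superpositions are constructed in Section 3, and their basic properties are derived in Section 4. Section 5 estimates the error of the averaged state. Section 6 states and proves the main theorem. Three lemmas are proved in the appendix.

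## 2. Preliminaries

We write $\hat g(\xi)=\int e^{-iy\cdot\xi}g\,dy$, $(g_1,g_2)=\int\bar g_1g_2\,dy$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. Let $\mathcal L_s$ be the set of operators $y^\alpha(\varepsilon\partial_y)^\beta$ of order $|\alpha|+|\beta|\le s$, and put

$$
\|g\|_{s,p}=\Big(\sum_{L\in\mathcal L_s}\|Lg\|_{L^p}^2\Big)^{1/2},\qquad \|g\|_s=\|g\|_{s,2}.
$$

The Hilbert space with norm $\|\cdot\|_s$ is denoted by $\Sigma^s$. After scaling, the Sobolev inequalities read

$$
\|g\|_{s,p}\le C\varepsilon^{\frac3p-\frac32}\|g\|_{s+2}\quad(2\le p\le\infty),\qquad
\|g\|_{L^\infty}\le C\varepsilon^{-\frac3p}\|g\|_{1,p}\quad(p>3). \tag{2.1}
$$

Operators are identified with their kernels, and $g_1\otimes\bar g_2$ is the kernel $g_1(y)\bar g_2(y')$. The Wigner transform of a kernel $G$ is

$$
W[G](x,v)=(2\pi)^{-3}\int G\big(x+\tfrac{\varepsilon\zeta}2,\,x-\tfrac{\varepsilon\zeta}2\big)e^{-iv\cdot\zeta}\,d\zeta .
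$$

Each value of the Fourier transform of $W[g_1\otimes\bar g_2]$ has the form $(g_2,Dg_1)$, where $D$ is a unitary phase space translation. This and Plancherel's theorem give

$$
\|W[g_1\otimes\bar g_2]\|_{H^{-4}(\mathbb R^6)}\le C\|g_1\|_{L^2}\|g_2\|_{L^2},\qquad
\|W[G]\|_{L^2}=(2\pi\varepsilon)^{-3/2}\|G\|_{L^2}. \tag{2.2}
$$

Our assumptions are as follows.

- **(A1)** Smooth classical data: $f_0\in C_c^\infty(\mathbb R^6)$, $f_0\ge0$ and $f_0\not\equiv0$.
- **(A2)** A grid that resolves the beams: $\{z_j\}=h\mathbb Z^6\cap\operatorname{supp}f_0$, where $0<h\le\varepsilon^{1/2+\nu}$ for a fixed $\nu>0$.
- **(A3)** Random phases: the $\vartheta_j$ are independent and uniform on $[0,2\pi]$.
- **(A4)** High frequency: $0<\varepsilon\le\varepsilon_0$, with $\varepsilon_0$ sufficiently small.

Constants, including $\varepsilon_0$, may depend on $f_0$, $\nu$, $T$, Sobolev indices and the parameter $\kappa$ introduced below. They never depend on $\varepsilon$, $h$ or the phases.

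Under (A1), equation (1.2) has a unique global smooth solution, compactly supported on bounded time intervals [18, 22]. In particular, all derivatives of $\bar V$ are bounded on $[0,T]\times\mathbb R^3$. For Schwartz data, (1.1) has a unique global solution, which remains a Schwartz function and conserves the $L^2$ norm [6, 2].

We use two standard inequalities. The first is an energy estimate. Let $\Phi(t,y)$ be a real bounded potential with $|(\varepsilon\partial_y)^\beta\nabla\Phi|\le C_\beta$ for all $\beta$. Then the propagator of $i\varepsilon\partial_t=H:=-\frac{\varepsilon^2}2\Delta+\Phi$ satisfies

$$
\|U(t,\tau)g\|_s\le e^{C_s(t-\tau)}\|g\|_s,\qquad 0\le\tau\le t\le T. \tag{2.3}
$$

Indeed, for $L\in\mathcal L_s$ the commutator $\varepsilon^{-1}[L,H]$ is a combination of elements of $\mathcal L_s$ with bounded coefficients.

The second is a concentration inequality. For a Lipschitz function $F$ of the phases,

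$$
\|F-\mathbb EF\|_{L^r(\mathbb P)}\le C\sqrt r\,\big\||\nabla_\vartheta F|\big\|_{L^r(\mathbb P)},\qquad r\ge2, \tag{2.4}
$$

with an absolute constant $C$. For independent standard Gaussians this is the Maurey–Pisier inequality [20]. It carries over because a uniform variable is a Lipschitz function of a Gaussian one.

## 3. Gaussian Beam Superpositions

### 3.1. Initial Data

For $z=(x,v)$ let

$$
\varphi_z(y)=(\pi\varepsilon)^{-3/4}\exp\Big(\frac{iv\cdot(y-x)}\varepsilon-\frac{|y-x|^2}{2\varepsilon}\Big),\qquad \psi_j=h^3\sqrt{f_0(z_j)}\,\varphi_{z_j}.
$$

Thus $u_0=\sum_je^{i\vartheta_j}\psi_j$.

### 3.2. Long and Short Range Potentials

Fix $0<\kappa\le1/50$ and set

$$
\lambda=\varepsilon^{-\frac12-4\kappa},\qquad \theta=\varepsilon^{5\kappa},\qquad q=\varepsilon^{-12\kappa},\qquad p=\frac1{2\kappa},\qquad k=\lceil5/\kappa\rceil. \tag{3.1}
$$

These are, in order, a cutoff frequency, a kick size, a moment exponent, a Lebesgue exponent and the order of the superposition. They satisfy

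$$
\varepsilon^{-1}\lambda^{-2+6/p}=\varepsilon^{2\kappa-48\kappa^2}\le\varepsilon^\kappa,\qquad \sqrt q\,\varepsilon^{3/p}=1,\qquad \varepsilon\lambda\le\theta. \tag{3.2}
$$

Let $\chi$ be smooth and radial, with $0\le\chi\le1$, $\chi=1$ for $|\xi|\le1$ and $\chi=0$ for $|\xi|\ge2$. Split the kernel as

$$
K=K_L+K_S,\qquad \hat K_L(\xi)=\pm\chi(\xi/\lambda)|\xi|^{-2}.
$$

Then $K_S(y)=\lambda K_1(\lambda y)$ for a fixed function $K_1$. Both $K_1$ and $\nabla K_1$ decay rapidly, and near the origin they are $O(|y|^{-1})$ and $O(|y|^{-2})$, respectively. Hence

$$
\|K_S\|_{L^r}\le C\lambda^{1-3/r}\quad(1\le r<3),\qquad \|\nabla K_S\|_{L^1}\le C\lambda^{-1}. \tag{3.3}
$$

Define

$$
H_w=-\frac{\varepsilon^2}2\Delta+K_L*\bar\rho+w,\qquad
\mathcal N(g_1,g_2,g_3)=\varepsilon^{-1}\big(K_S*(g_1\bar g_2)\big)g_3 .
$$

Equation (1.1) is then equivalent to

$$
iu_t=\varepsilon^{-1}H_wu+\mathcal N(u,u,u),\qquad w=K_L*(|u|^2-\bar\rho). \tag{3.4}
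$$

Until Section 6 we drop the second relation in (3.4) and regard $w$ as a given deterministic potential.

**Definition 3.1.** A real potential $w$ is *admissible*, written $w\in\mathcal W$, if

$$
w(t,y)=\int_{|\xi|\le2\lambda}a(t,\xi)e^{i\xi\cdot y}d\xi,\qquad
|a(t,\xi)|\le\frac1{\varepsilon|\xi|^2},\qquad \int|a(t,\xi)|\,d\xi\le\frac\varepsilon\theta,
$$

where $a$ is measurable and is continuous in $t\in[0,T]$.

By (3.2), $|(\varepsilon\partial)^\beta\nabla w|\le C_\beta$ for $w\in\mathcal W$. The propagator $U_w$ of $H_w$ therefore satisfies (2.3) uniformly on $\mathcal W$. All constants below are independent of $w$ and of $t\in[0,T]$.

### 3.3. Higher Order Superpositions

The superposition of order zero is

$$
u^{(0)}(t)=\sum_je^{i\vartheta_j}U_w(t,0)\psi_j .
$$

We propagate the beams exactly, since $w$ varies on a scale below the beam width. The corrections are

$$
u^{(m)}(t)=-i\sum_{m_1+m_2+m_3=m-1}\int_0^tU_w(t,\tau)\,\mathcal N\big(u^{(m_1)},u^{(m_2)},u^{(m_3)}\big)(\tau)\,d\tau. \tag{3.5}
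$$

The superposition of order $k$ is $u_k^w=\sum_{m=0}^ku^{(m)}$. It satisfies $u_k^w(0)=u_0$ and

$$
i\partial_tu_k^w=\varepsilon^{-1}H_wu_k^w+\mathcal N(u_k^w,u_k^w,u_k^w)-R^w, \tag{3.6}
$$

where

$$
R^w=\sum_{\substack{m_1,m_2,m_3\le k\\ m_1+m_2+m_3\ge k}}\mathcal N\big(u^{(m_1)},u^{(m_2)},u^{(m_3)}\big).
$$

## 4. Properties of the Superpositions

We write $Z=O_*(a)$ if $|Z|$ is bounded by a random variable whose $L^{bq}(\mathbb P)$ norm is at most $C_ba$, for every fixed $b\ge1$. By the inequalities of Hölder and Minkowski, such bounds can be added, multiplied and integrated over a parameter. By Markov's inequality,

$$
Z=O_*(a)\quad\Longrightarrow\quad |Z|\le Ca\ \text{ with probability at least }1-e^{-q}. \tag{4.1}
$$

### 4.1. Initial Data and Short Range Interaction

The next two lemmas are proved in the appendix.

**Lemma 4.1.** *Under (A1), (A2) and (A4), the following hold for every $s$.*

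- **(P1)** $\|\sum_jc_j\psi_j\|_s\le C_s\varepsilon^{3/2}(\sum_j|c_j|^2)^{1/2}$ *for all complex $c_j$.*
- **(P2)** $\sum_j\|\psi_j\|_s^2\le C_s$.
- **(P3)** *Every Schwartz seminorm of $W[\sum_j\psi_j\otimes\bar\psi_j]-f_0$ is $O(\varepsilon)$.*

**Lemma 4.2.** *For every $s$ and each $i\in\{1,2,3\}$,*

$$
\|\mathcal N(g_1,g_2,g_3)\|_s\le C\varepsilon^\kappa\|g_i\|_s\prod_{j\ne i}\|g_j\|_{s,p}. \tag{4.2}
$$

*Moreover,*

$$
\|\mathcal N(g_1,g_2,g_3)\|_3\le C\varepsilon^{-3}\|g_1\|_3\|g_2\|_3\|g_3\|_3. \tag{4.3}
$$

Suppose that $F$ is a locally Lipschitz function of $u_0$ whose derivative in any direction $g$ is bounded by $\Lambda(u_0)\|g\|_s$. Then (2.4) and (P1) give

$$
\|F-\mathbb EF\|_{L^r(\mathbb P)}\le C\sqrt r\,\varepsilon^{3/2}\|\Lambda\|_{L^r(\mathbb P)}. \tag{4.4}
$$

### 4.2. Representation with Monomials

Let $\mathcal B$ be the set of deterministic linear operators that have norm at most one on $\Sigma^s$ for all $s\le2k+9$. A *monomial of order zero* is an expression $Bu_0$ with $B\in\mathcal B$. A *monomial of order $m$* is an expression

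$$
X=B\,\mathcal N(X_1,X_2,X_3),\qquad B\in\mathcal B,
$$

where the $X_i$ are monomials whose orders add up to $m-1$. Thus $X$ is an odd polynomial in $u_0$, and it is real-linear in each of the $3m+1$ operators it contains. We denote its real derivative with respect to $u_0$ by $X'$, and the operator norm of $X'$ on $\Sigma^s$ by $\|X'\|_s$.

By (2.3) and (3.5), $u^{(m)}(t)$ is a finite sum of time integrals of bounded multiples of monomials of order $m$.

**Lemma 4.3.** *Let $X$ be a monomial of order $m\le k$, and let $s\le7+2(k-m)$. Then, uniformly in the operators,*

$$
\|X\|_s+\|X\|_{s,p}+\|X'\|_s=O_*(\varepsilon^{\kappa m}).
$$

*Proof.* We use induction on $m$. We first claim that

$$
\|X\|_{s'}+\|X'\|_{s'}=O_*(\varepsilon^{\kappa m}),\qquad s'\le s+2. \tag{4.5}
$$

For $m=0$ we have $X'=B$. Also $\mathbb E\|u_0\|_{s'}^2\le C$ by (P2), so $\|u_0\|_{s'}=O_*(1)$ by (4.4). For $m>0$ we use the product rule and (4.2), placing the differentiated factor in $\Sigma^{s'}$. The induction hypothesis applies to the $X_i$ with index $s'$, and (4.5) follows.

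It remains to bound $\|X\|_{s,p}$. Let $L\in\mathcal L_s$ and $Z=LX$. Since $X$ is odd, and $-u_0$ has the same law as $u_0$,

$$
\mathbb EZ(y)=0\qquad\text{for every }y.
$$

We have $\partial_{\vartheta_j}Z=LX'[ie^{i\vartheta_j}\psi_j]$. The loss $\varepsilon^{-3/2}$ in (2.1) is exactly compensated by the gain in (P1). Together with (P2) this gives

$$
\sup_y|\nabla_\vartheta Z(y)|\le C\|X'\|_{s+2},\qquad \int|\nabla_\vartheta Z(y)|^2dy\le C\|X'\|_s^2 . \tag{4.6}
$$

Apply (2.4) with $r=p$ at each point $y$ and integrate. By (4.5) and (4.6),

$$
\mathbb E\|Z\|_{L^p}^p\le C\,\mathbb E\int|\nabla_\vartheta Z|^pdy\le C\,\mathbb E\big[\|X'\|_{s+2}^{p-2}\|X'\|_s^2\big]\le C\varepsilon^{\kappa mp}.
$$

Hence $\mathbb E\|X\|_{s,p}\le C\varepsilon^{\kappa m}$.

Finally, apply (4.4) to $F=\|X\|_{s,p}$ with $r=bq$. By (2.1) we may take $\Lambda=C\varepsilon^{3/p-3/2}\|X'\|_{s+2}$. Therefore

$$
F-\mathbb EF=O_*\big(\sqrt q\,\varepsilon^{3/p}\varepsilon^{\kappa m}\big)=O_*(\varepsilon^{\kappa m}),
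$$

by (3.2). $\square$

### 4.3. Fluctuations

For a density $\sigma$ define

$$
N_1(\sigma)=\|\nabla K*\sigma\|_{L^2},\qquad N_2(\sigma)=\int_{|\xi|\le2\lambda}\frac{|\hat\sigma(\xi)|}{|\xi|^2}\,d\xi .
$$

Splitting the frequencies at $|\xi|=1$ shows that

$$
N_1(\sigma)+N_2(\sigma)\le C\|\sigma\|_{L^1\cap L^2}. \tag{4.7}
$$

For a kernel $G$ with diagonal $\sigma(y)=G(y,y)$, put

$$
\mathcal M(G)=\|W[G]\|_{H^{-4}}+N_1(\sigma)+\varepsilon^{4\kappa}N_2(\sigma).
$$

By (2.2) and (4.7),

$$
\mathcal M(g_1\otimes\bar g_2)+\mathcal M(g_2\otimes\bar g_1)\le C\|g_1\|_{L^2}\|g_2\|_{L^2\cap L^\infty}. \tag{4.8}
$$

**Lemma 4.4.** *Let $X_1,X_2$ be monomials of order at most $k$. Let $G=X_1\otimes\bar X_2-\mathbb E[X_1\otimes\bar X_2]$, with diagonal $\sigma$. Then, uniformly in the operators,*

$$
\|\hat\sigma(\xi)\|_{L^2(\mathbb P)}\le C\varepsilon^{3/2}\langle\varepsilon\xi\rangle^{-4},\qquad \mathcal M(G)=O_*(\varepsilon).
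$$

*Proof.* The Fourier transform of a product $g_1\bar g_2$ is bounded by $C\langle\varepsilon\xi\rangle^{-4}\|g_1\|_4\|g_2\|_4$. The first estimate thus follows from (4.4) with $r=2$ and Lemma 4.3. In the same way, each value of the Fourier transform of $W[G]$ has $L^2(\mathbb P)$ norm at most $C\varepsilon^{3/2}$. Consequently,

$$
\mathbb E\|W[G]\|_{H^{-4}}^2\le C\varepsilon^3,\qquad
\mathbb EN_1(\sigma)^2\le C\varepsilon^3\int\frac{d\xi}{|\xi|^2\langle\varepsilon\xi\rangle^8}\le C\varepsilon^2,
$$

and $\mathbb EN_2(\sigma)\le C\varepsilon^{3/2}\lambda=C\varepsilon^{1-4\kappa}$. Thus $\mathbb E\mathcal M(G)\le C\varepsilon$.

By (2.1) and Lemma 4.3, $\|X_i\|_{L^\infty}=O_*(\varepsilon^{-6\kappa})$. By (4.8) we can then apply (4.4) to $\mathcal M(G)$ with $\Lambda=O_*(\varepsilon^{-6\kappa})$. This yields

$$
\mathcal M(G)-\mathbb E\mathcal M(G)=O_*(\varepsilon^{3/2-12\kappa}),
$$

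which is $O_*(\varepsilon)$ since $\kappa\le1/50$. $\square$

## 5. Error Estimates for the Averaged State

For a deterministic $w\in\mathcal W$ let

$$
\Gamma^w=\mathbb E\big[u_k^w\otimes\bar u_k^w\big],\qquad \rho^w=\mathbb E|u_k^w|^2 .
$$

**Theorem 5.1.** *For all $w\in\mathcal W$ and $t\in[0,T]$,*

$$
\|W[\Gamma^w(t)]-f(t)\|_{L^2}+\|\rho^w(t)-\bar\rho(t)\|_{L^1\cap L^2}\le C\varepsilon+C\int_0^t\|\nabla w(\tau)\|_{L^2}\,d\tau .
$$

We measure kernels in the norm

$$
|||G|||=\varepsilon^{-3/2}\Big(\sum_{L,L'\in\mathcal L_2}\|L_yL'_{y'}G\|_{L^2(\mathbb R^6)}^2\Big)^{1/2}.
$$

This norm is invariant under taking adjoints. By (2.3), the map $G\mapsto U_wGU_w^*$ is uniformly bounded in it. The inequality (2.1) in the first variable gives $|G(y,y)|\le C\varepsilon^{-3/2}\|G(\cdot,y)\|_2$. Since $\langle y\rangle^{-2}\in L^2$, this and (2.2) imply

$$
\|W[G]\|_{L^2}+\|G(y,y)\|_{L^1\cap L^2}\le C|||G|||. \tag{5.1}
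$$

By (3.6),

$$
i\varepsilon\partial_t\Gamma^w=[H_w,\Gamma^w]+M-M^*,\qquad
M=\mathbb E\Big[\big((K_S*|u_k^w|^2)u_k^w-\varepsilon R^w\big)\otimes\bar u_k^w\Big]. \tag{5.2}
$$

The main point is that $M$ is small. The following bound is proved in Section 5.1.

**Theorem 5.2.** *For all $w\in\mathcal W$ and $t\in[0,T]$,*

$$
|||M|||\le C\varepsilon^2+C\varepsilon\|\rho^w-\bar\rho\|_{L^2}.
$$

*Proof of Theorem 5.1.* We use the variables $x=(y+y')/2$ and $\zeta=(y-y')/\varepsilon$. Then

$$
dy\,dy'=\varepsilon^3dx\,d\zeta,\qquad \varepsilon\nabla_y=\tfrac\varepsilon2\nabla_x+\nabla_\zeta,\qquad \varepsilon\nabla_{y'}=\tfrac\varepsilon2\nabla_x-\nabla_\zeta .
$$

It follows that $|||G|||$ is bounded by a fixed Schwartz seminorm of $G$ as a function of $(x,\zeta)$, or equivalently of $W[G]$.

Let $\gamma=\int f(t,x,v)e^{iv\cdot\zeta}dv$. This is a Schwartz function of $(x,\zeta)$, with $W[\gamma]=f$ and diagonal $\bar\rho$. Equation (1.2) becomes

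$$
i\varepsilon\partial_t\gamma=\big[-\tfrac{\varepsilon^2}2\Delta,\gamma\big]+\varepsilon\,\zeta\cdot\nabla\bar V(x)\,\gamma .
$$

By Taylor's formula, the last term differs from $[\bar V,\gamma]$ by $O(\varepsilon^3)$ in every Schwartz seminorm. Since $\bar\rho$ is smooth, $\bar V-K_L*\bar\rho$ and all its derivatives are smaller than any power of $\varepsilon$. Moreover,

$$
[w,\gamma]=\varepsilon\int_{-1/2}^{1/2}\zeta\cdot\nabla w(x+\varepsilon r\zeta)\,dr\;\gamma(x,\zeta).
$$

The frequencies of $w$ are at most $2\lambda\le2/\varepsilon$, so $\|(\varepsilon\partial)^\beta\nabla w\|_{L^2}\le C\|\nabla w\|_{L^2}$. Integrating first in $x$, we find $|||[w,\gamma]|||\le C\varepsilon\|\nabla w\|_{L^2}$. Altogether,

$$
|||\,i\varepsilon\partial_t\gamma-[H_w,\gamma]\,|||\le C\varepsilon^3+C\varepsilon\|\nabla w\|_{L^2}. \tag{5.3}
$$

Put $D(t)=|||\Gamma^w(t)-\gamma(t)|||$. Since $\Gamma^w(0)=\sum_j\psi_j\otimes\bar\psi_j$, property (P3) gives $D(0)\le C\varepsilon$. Duhamel's formula, together with (5.1)–(5.3) and Theorem 5.2, yields

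$$
D(t)\le C\varepsilon+C\int_0^t\big(D(\tau)+\|\nabla w(\tau)\|_{L^2}\big)\,d\tau .
$$

Gronwall's inequality and (5.1) complete the proof. $\square$

### 5.1. Proof of Theorem 5.2

By Lemmas 4.2 and 4.3, $\|R^w\|_3=O_*(\varepsilon^5)$. The residual therefore contributes at most $C\varepsilon^{9/2}$ to $|||M|||$.

For the other term we use the Leibniz rule. It suffices to consider

$$
M_0=\mathbb E\big[(\Phi Z_1)\otimes\bar Z_2\big],\qquad \Phi=(\varepsilon\partial)^\beta K_S*|u_k^w|^2,\qquad Z_i=L_iu_k^w,
$$

with $|\beta|\le2$ and $L_i\in\mathcal L_2$, and to prove that

$$
\|M_0\|_{L^2}\le C\varepsilon^{3/2}\big(\varepsilon^2+\varepsilon\|\rho^w-\bar\rho\|_{L^2}\big). \tag{5.4}
$$

The $Z_i$ have mean zero. By (2.4), (4.4), (4.6) and Lemma 4.3, for every $y$ and every deterministic $g$,

$$
\|Z_i(y)\|_{L^2(\mathbb P)}\le C,\qquad \|(g,Z_i)\|_{L^4(\mathbb P)}\le C\varepsilon^{3/2}\|g\|_{L^2}. \tag{5.5}
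$$

For a deterministic Hilbert–Schmidt operator $Q$, the singular value decomposition and Minkowski's inequality then give

$$
\big\|\,\|QZ_i\|_{L^2}\big\|_{L^4(\mathbb P)}\le C\varepsilon^{3/2}\|Q\|_{HS}. \tag{5.6}
$$

We split $\Phi=\mathbb E\Phi+\tilde\Phi$, and correspondingly $M_0=M_1+M_2$.

**Estimate of $M_1$.** By (5.5) and duality, $\|\mathbb E[Z_1(y)\bar Z_2]\|_{L^2}\le C\varepsilon^{3/2}$ for each $y$. Hence $\|M_1\|_{L^2}\le C\varepsilon^{3/2}\|\mathbb E\Phi\|_{L^2}$. The Fourier multiplier of $(\varepsilon\partial)^\beta K_S$ vanishes for $|\xi|\le\lambda$ and is bounded by $\lambda^{-2}\le\varepsilon$. As $\bar\rho$ is smooth,

$$
\|\mathbb E\Phi\|_{L^2}\le\varepsilon\|\rho^w-\bar\rho\|_{L^2}+C\varepsilon^2 .
$$

So $M_1$ satisfies (5.4).

**Estimate of $M_2$.** Let $\|Q\|_{HS}=1$. By Fourier inversion,

$$
\operatorname{Tr}(QM_2)=(2\pi)^{-3}\int\mathbb E\Big[\widehat{\tilde\Phi}(\xi)\,F_\xi\Big]d\xi,\qquad F_\xi=\big(Z_2,Qe^{i\xi\cdot y}Z_1\big).
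$$

Since $\tilde\Phi$ has mean zero, we may replace $F_\xi$ by $F_\xi-\mathbb EF_\xi$. We apply (4.4) to $F_\xi$ with

$$
\Lambda=\|(u_k^w)'\|_2\,\big(\|Qe^{i\xi\cdot y}Z_1\|_{L^2}+\|Q^*Z_2\|_{L^2}\big).
$$

By (5.6) and Lemma 4.3, $\|\Lambda\|_{L^2(\mathbb P)}\le C\varepsilon^{3/2}$. Therefore $\|F_\xi-\mathbb EF_\xi\|_{L^2(\mathbb P)}\le C\varepsilon^3$. By Lemma 4.4,

$$
\big\|\widehat{\tilde\Phi}(\xi)\big\|_{L^2(\mathbb P)}\le C\varepsilon^{3/2}|\xi|^{-2}\langle\varepsilon\xi\rangle^{-2}.
$$

The Cauchy–Schwarz inequality now gives

$$
|\operatorname{Tr}(QM_2)|\le C\varepsilon^{9/2}\int\frac{d\xi}{|\xi|^2\langle\varepsilon\xi\rangle^2}\le C\varepsilon^{7/2}.
$$

Taking the supremum over $Q$ proves (5.4) for $M_2$. $\square$

## 6. The Classical Limit and Error Estimates in Max Norm

### 6.1. Main Result

**Theorem 6.1.** *Let $T>0$ and $0<\kappa\le1/50$, and assume (A1)–(A4). For either sign of $K$, let $u$ solve (1.1) with the data (1.3), and let $f$ solve (1.2). With probability at least $1-\exp(-\varepsilon^{-12\kappa})$, the following estimates hold for all $t\in[0,T]$:*

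$$
\|W[u\otimes\bar u]-f\|_{H^{-4}(\mathbb R^6)}+\|\nabla V-\nabla\bar V\|_{L^2(\mathbb R^3)}\le C\varepsilon, \tag{6.1}
$$

*and*

$$
\|u\|_{L^\infty}\le C\varepsilon^{-6\kappa},\qquad
\|V-\bar V\|_{L^\infty}\le C\varepsilon^{1-4\kappa},\qquad
\|\nabla V-\nabla\bar V\|_{L^\infty}\le C\varepsilon^{\frac12-8\kappa}. \tag{6.2}
$$

The Borel–Cantelli lemma gives the following consequence.

**Corollary 6.2.** *Along $\varepsilon=1/n$, almost surely, $W[u\otimes\bar u]\to f$ in $H^{-4}$ and $\nabla V\to\nabla\bar V$ in $L^2\cap L^\infty$, locally uniformly in $t\ge0$. In particular, every solution of (1.2) with data as in (A1) is a semiclassical limit of pure states.*

The potential $w$ in (3.4) is random, so the estimates of Section 4 cannot be applied to it directly. We need the following uniform version, which is proved in Section 6.2.

**Theorem 6.3.** *Let $G^w=u_k^w\otimes\bar u_k^w-\Gamma^w$. Then*

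$$
\sup_{w\in\mathcal W}\ \sup_{0\le t\le T}\Big(\|u_k^w\|_3+\|u_k^w\|_{3,p}+\varepsilon^{-5}\|R^w\|_3+\varepsilon^{-1}\mathcal M(G^w)\Big)=O_*(1).
$$

*Proof of Theorem 6.1.* By (4.1), the supremum in Theorem 6.3 is at most $C$ with probability at least $1-e^{-q}$. We fix phases for which this holds. The rest of the argument is deterministic.

Let $\sigma=|u|^2-\bar\rho$. Theorems 5.1 and 6.3, with $w=0$ and $t=0$, give $N_2(\sigma(0))\le C\varepsilon^{1-4\kappa}$. The function $N_2(\sigma(t))$ is continuous. For small $\varepsilon$ there is therefore a largest $T_*\in(0,T]$ such that

$$
N_2(\sigma(t))\le\varepsilon^{1-5\kappa}=\varepsilon/\theta,\qquad 0\le t\le T_*. \tag{6.3}
$$

Set

$$
w(t)=K_L*\sigma(\min(t,T_*)).
$$

By conservation of mass, $|\hat\sigma|\le C$. Together with (6.3), this shows that $w\in\mathcal W$. Below, $\Gamma^w$ and $\rho^w$ are the deterministic maps of Section 5 evaluated at this particular $w$.

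**Comparison with the high order superposition.** On $[0,T_*]$ the function $u$ solves (3.4) with this $w$. Let $e=u-u_k^w$, so that $e(0)=0$, and subtract (3.6) from (3.4). We use (4.2) for the terms linear in $e$ and (4.3) for the others. By (2.3),

$$
\|e(t)\|_3\le C\varepsilon^5+C\int_0^t\big(\|e\|_3+\varepsilon^{-3}\|e\|_3^2+\varepsilon^{-3}\|e\|_3^3\big)\,d\tau .
$$

As long as $\|e\|_3\le\varepsilon^3$, Gronwall's inequality gives $\|e\|_3\le C\varepsilon^5$. By continuity, this bound holds on all of $[0,T_*]$. The loss in the Sobolev inequality is now harmless:

$$
\|u\|_{L^\infty}\le C\varepsilon^{-3/2}\|e\|_3+C\varepsilon^{-3/p}\|u_k^w\|_{3,p}\le C\varepsilon^{-6\kappa}. \tag{6.4}
$$

By (4.8) we also have $\mathcal M(u\otimes\bar u-u_k^w\otimes\bar u_k^w)\le C\varepsilon$. Hence

$$
\mathcal M(u\otimes\bar u-\Gamma^w)\le C\varepsilon. \tag{6.5}
$$

**Closing the estimate.** Since $0\le\chi\le1$, we have $\|\nabla w\|_{L^2}\le N_1(\sigma)$ on $[0,T_*]$. Combining (6.5), Theorem 5.1 and (4.7), we obtain

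$$
\|W[u\otimes\bar u]-f\|_{H^{-4}}+N_1(\sigma)+\varepsilon^{4\kappa}N_2(\sigma)\le C\varepsilon+C\int_0^tN_1(\sigma(\tau))\,d\tau .
$$

By Gronwall's inequality the left side is at most $C\varepsilon$. In particular, $N_2(\sigma)\le C\varepsilon^{1-4\kappa}$. For small $\varepsilon$ this is strictly below the bound in (6.3), so $T_*=T$. This proves (6.1), and (6.4) is the first estimate in (6.2).

Finally, $V-\bar V=w+K_S*\sigma$, and $\|\sigma\|_{L^\infty}\le C\varepsilon^{-12\kappa}$ by (6.4). For $j=0,1$, (3.3) gives

$$
\|\nabla^j(V-\bar V)\|_{L^\infty}\le C\lambda^j\big(N_2(\sigma)+\lambda^{-2}\varepsilon^{-12\kappa}\big)\le C\lambda^j\varepsilon^{1-4\kappa}.
$$

These are the remaining estimates in (6.2). $\square$

**Remark 6.1.** The rate for the force in (6.1) cannot be improved, even at $t=0$. The variance of $|u_0(y)|^2$ equals $(\sum_j|\psi_j(y)|^2)^2-\sum_j|\psi_j(y)|^4$. By (P3), and since $\max_j\|\psi_j\|_{L^\infty}\to0$, its integral tends to $\|\bar\rho(0)\|_{L^2}^2$. Hence $\mathbb E\|\sigma(0)\|_{L^2}^2\ge c>0$. On the other hand, $\|\sigma\|_{L^2}^2\le N_1(\sigma)\|\nabla\sigma\|_{L^2}$, and $\|\nabla\sigma(0)\|_{L^2}=O_*(\varepsilon^{-1})$ by Lemma 4.3. It follows that $\mathbb EN_1(\sigma(0))^2\ge c\varepsilon^2$.

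**Remark 6.2.** Some phases must be excluded. If all terms of (1.3) are in phase at a point $y$ with $\bar\rho(0,y)>0$, then $|u_0(y)|\ge ch^{-3}\varepsilon^{3/4}\ge c\varepsilon^{-3/4}$.

**Remark 6.3.** The beams enter the proof of Theorem 6.1 only through (P1)–(P3). The theorem therefore holds for $u_0=\sum_je^{i\vartheta_j}\psi_j$ with any finite family of Schwartz functions having these properties.

### 6.2. Proof of Theorem 6.3

The idea is to write all the propagators $U_w$ as averages of one fixed family of operators, with weights that are bounded in $L^{q'}$, where $q'=q/(q-1)$. The following lemma is proved in Appendix A.3.

**Lemma 6.3.** *There are a probability space $(\Omega,\pi)$ and strongly measurable operators $B_\omega(t,\tau)\in\mathcal B$, independent of $w$, with the following property. For every $w\in\mathcal W$ there is a function $d_w\ge0$ such that $\|d_w\|_{L^{q'}(\pi)}\le C$ and*

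$$
U_w(t,\tau)g=\int_\Omega B_\omega(t,\tau)g\;d_w(\omega)\,d\pi(\omega)
$$

*in $\Sigma^s$, for all $g\in\Sigma^s$, $s\le2k+9$ and $0\le\tau\le t\le T$.*

**Uniformity in $w$.** Let $Y(B_1,\dots,B_l)$ be a monomial as in Lemma 4.3, or a centered product as in Lemma 4.4, viewed as a function of its operators. Thus $l\le6k+2$. Let $N$ be one of the norms $\|\cdot\|_7$, $\|\cdot\|_{7,p}$ in the first case, and let $N=\mathcal M$ in the second. Those lemmas give a bound $N(Y)=O_*(a)$, uniformly for $B_i\in\mathcal B$.

Fix times $\tau_i\le t_i$. Since $Y$ is real-linear in each operator, we can insert Lemma 6.3 with a separate variable $\omega_i$ in each argument. Hölder's inequality then gives, for every $w\in\mathcal W$,

$$
N\big(Y(U_w(t_1,\tau_1),\dots,U_w(t_l,\tau_l))\big)
\le C^l\Big(\int_{\Omega^l}N\big(Y(B_{\omega_1},\dots,B_{\omega_l})\big)^q\,d\pi^{\otimes l}\Big)^{1/q},
$$

where $B_{\omega_i}=B_{\omega_i}(t_i,\tau_i)$. The right side does not depend on $w$. By Jensen's inequality and Fubini's theorem, its $L^{bq}(\mathbb P)$ norm is at most $C_ba$.

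We now integrate over the time variables in (3.5). For each fixed $t$ and $m\le k$, we get

$$
\sup_{w}\big(\|u^{(m)}(t)\|_7+\|u^{(m)}(t)\|_{7,p}\big)=O_*(\varepsilon^{\kappa m}),\qquad
\sup_w\mathcal M(G^w(t))=O_*(\varepsilon). \tag{6.6}
$$

**Uniformity in $t$.** The operators $H_w:\Sigma^7\to\Sigma^5$ are uniformly bounded. By (3.5), (4.2) and (6.6),

$$
\sup_w\|\partial_tu^{(m)}(t)\|_5=O_*(\varepsilon^{\kappa m-1}).
$$

With (2.1) and (4.8), this implies

$$
\sup_w\|\partial_tu^{(m)}(t)\|_{3,p}=O_*(\varepsilon^{\kappa m-5/2}),\qquad
\sup_w\mathcal M(\partial_tG^w(t))=O_*(\varepsilon^{-5/2}).
$$

Divide $[0,T]$ into $O(\varepsilon^{-4})$ intervals $I$ of length at most $\varepsilon^4$. On each of them, we use (6.6) at the left endpoint and integrate the time derivative. This gives

$$
\sup_w\sup_{t\in I}\big(\|u^{(m)}\|_3+\|u^{(m)}\|_{3,p}\big)=O_*(\varepsilon^{\kappa m}),\qquad
\sup_w\sup_{t\in I}\mathcal M(G^w)=O_*(\varepsilon).
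$$

Taking the maximum over the intervals multiplies the $L^{bq}(\mathbb P)$ norms by at most $(C\varepsilon^{-4})^{1/q}\le C$. The same bounds therefore hold with $I=[0,T]$.

Summing over $m$ gives the estimates for $u_k^w$. By (4.2), $\sup_{w,t}\|R^w\|_3=O_*(\varepsilon^{\kappa(k+1)})$, and $\kappa(k+1)\ge5$. $\square$

## Appendix A. Proofs

### A.1. Proof of Lemma 4.1

Let $L\in\mathcal L_s$ and $z=(x,v)\in\operatorname{supp}f_0$. Then $L\varphi_z$ equals $\varphi_z$ times a polynomial in $(y-x)/\sqrt\varepsilon$, of degree at most $s$ and with bounded coefficients. Evaluating the Gaussian integral gives, for $z,z'\in\operatorname{supp}f_0$,

$$
|(L\varphi_z,L\varphi_{z'})|\le Ce^{-|z-z'|^2/(8\varepsilon)}.
$$

With $z=z'$ this proves (P2). Since $h\le\sqrt\varepsilon$,

$$
\sum_l|(L\psi_j,L\psi_l)|\le Ch^6\sum_le^{-|z_j-z_l|^2/(8\varepsilon)}\le C\varepsilon^3 .
$$

Schur's test then gives (P1).

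For (P3), note that $W[\varphi_z\otimes\bar\varphi_z](z')=E_\varepsilon(z'-z)$, where $E_\varepsilon(z)=(\pi\varepsilon)^{-3}e^{-|z|^2/\varepsilon}$. Hence

$$
W\Big[\sum_j\psi_j\otimes\bar\psi_j\Big](z')=h^6\sum_jf_0(z_j)E_\varepsilon(z'-z_j).
$$

By Poisson summation, for $F\in C_c^\infty(\mathbb R^6)$ and $m\ge7$,

$$
\Big|h^6\sum_{z\in h\mathbb Z^6}F(z)-\int F\Big|\le C_mh^m\|\nabla^mF\|_{L^1}.
$$

Apply this to $F(z)=f_0(z)\langle z'\rangle^n\partial^\alpha E_\varepsilon(z'-z)$. By (A2), the right side is at most $C\varepsilon^{\nu m-|\alpha|/2}$, uniformly in $z'$. Taking $m$ large, we see that the sum differs from $f_0*E_\varepsilon$ by $O(\varepsilon)$ in every Schwartz seminorm. Finally, $E_\varepsilon$ has unit mass, vanishing first moments and second moments of size $\varepsilon$. Thus $f_0*E_\varepsilon-f_0=O(\varepsilon)$ in the same sense. $\square$

### A.2. Proof of Lemma 4.2

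Let $1/r=1-2/p$. If $g_3$ is the factor in $L^2$, Hölder's inequality gives

$$
\|K_S*(g_1\bar g_2)\|_{L^\infty}\le\|K_S\|_{L^r}\|g_1\|_{L^p}\|g_2\|_{L^p}.
$$

If $g_1$ or $g_2$ is the factor in $L^2$, then $g_1\bar g_2\in L^a$ with $1/a=1/2+1/p$. By Young's inequality, convolution with $K_S\in L^r$ maps $L^a$ to $L^{a'}$, where $1/a'=1/2-1/p$. In all three cases, (3.3) yields

$$
\|\mathcal N(g_1,g_2,g_3)\|_{L^2}\le C\varepsilon^{-1}\lambda^{-2+6/p}\|g_i\|_{L^2}\prod_{j\ne i}\|g_j\|_{L^p}. \tag{A.1}
$$

The same argument applies with $p$ replaced by $\infty$.

For $L\in\mathcal L_s$, the Leibniz rule writes $L\mathcal N(g_1,g_2,g_3)$ as a finite sum of terms $\mathcal N(L_1g_1,L_2g_2,L_3g_3)$. The orders of the $L_j$ add up to at most $s$, and all powers of $y$ are placed in $L_3$. Now (4.2) follows from (A.1) and (3.2).

If $s=3$, at least two of the $L_j$ have order at most one. We bound these two factors in $L^\infty$ by (2.1), and use (A.1) with $p=\infty$. Since $\varepsilon^{-1}\lambda^{-2}\le1$, this gives (4.3). $\square$

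### A.3. Proof of Lemma 6.3

Let

$$
\mathcal Y=[0,T]\times\{|\xi|\le2\lambda\}\times\{0,1,2,3\}.
$$

To each point $(t,\xi,j)\in\mathcal Y$ we associate the function $c(y)=\cos(\xi\cdot y+j\pi/2)$. For $w\in\mathcal W$ with amplitude $a$, set

$$
(a_0,a_1,a_2,a_3)=\big((\operatorname{Re}a)_+,\ (\operatorname{Im}a)_+,\ (\operatorname{Re}a)_-,\ (\operatorname{Im}a)_-\big).
$$

Since $w$ is real,

$$
w(t,y)=\sum_{j=0}^3\int a_j(t,\xi)\cos(\xi\cdot y+j\pi/2)\,d\xi. \tag{A.2}
$$

Let $\mu_w$ be the measure on $\mathcal Y$ with density $a_j/(\varepsilon\theta)$. Let $\mu$ be the probability measure on $\mathcal Y$ with density proportional to $|\xi|^{-2}$. By Definition 3.1, for small $\varepsilon$,

$$
\mu_w(\mathcal Y)\le2T\theta^{-2},\qquad \frac{d\mu_w}{d\mu}\le\frac{C\lambda}{\varepsilon^2\theta}\le\varepsilon^{-3}. \tag{A.3}
$$

Let $\Omega$ be the space of finite point configurations in $\mathcal Y$, and let $n(\omega)$ be the number of points of $\omega$. Denote by $\pi$ and $\pi_w$ the laws of the Poisson processes with intensities $\mu$ and $\mu_w$. Then

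$$
p_w(\omega):=\frac{d\pi_w}{d\pi}(\omega)=e^{1-\mu_w(\mathcal Y)}\prod_{\eta\in\omega}\frac{d\mu_w}{d\mu}(\eta)\le e\,\varepsilon^{-3n(\omega)}. \tag{A.4}
$$

**The kicked propagators.** Let $t_1<\dots<t_m$ be the times of those points of $\omega$ that lie in $(\tau,t)$. They are almost surely distinct. Let $c_1,\dots,c_m$ be the corresponding functions. With $U_0$ the propagator for $w=0$, define

$$
J_\omega(t,\tau)=U_0(t,t_m)(1-i\theta c_m)U_0(t_m,t_{m-1})\cdots(1-i\theta c_1)U_0(t_1,\tau).
$$

Because $c$ is real, $|1-i\theta c|\le1+\theta^2$. For $L\in\mathcal L_s$, the commutator $[L,\theta c]$ has norm at most $C\theta\varepsilon\lambda\le C\theta^2$ from $\Sigma^s$ to $L^2$, by (3.2). Each kick therefore has norm at most $e^{C_s\theta^2}$ on $\Sigma^s$. Together with (2.3), this gives a constant $C_*$ such that

$$
B_\omega(t,\tau):=\frac{J_\omega(t,\tau)}{b(\omega)}\in\mathcal B,\qquad b(\omega)=e^{C_*(T+\theta^2n(\omega))}.
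$$

**The average.** Multiply out the product defining $J_\omega$. The terms with exactly $l$ factors $-i\theta c$ form a sum over the time-ordered $l$-tuples of distinct points of $\omega$. The $l$-th factorial moment measure of the Poisson process is $\mu_w^{\otimes l}$; see [11, Chapter 4]. By (A.2), the $\pi_w$-average of this sum is therefore

$$
\Big(\frac{-i}\varepsilon\Big)^l\int_{\tau<t_1<\dots<t_l<t}U_0(t,t_l)w(t_l)U_0(t_l,t_{l-1})\cdots w(t_1)U_0(t_1,\tau)\,dt_1\cdots dt_l .
$$

This is the $l$-th term of the Dyson series for $U_w(t,\tau)$. Summation and integration can be interchanged, since $n$ has finite exponential moments under $\pi_w$. Thus

$$
U_w(t,\tau)g=\int J_\omega(t,\tau)g\,d\pi_w(\omega),
$$

which is the claimed identity with $d_w=b\,p_w$.

**The weights.** By (3.1), for small $\varepsilon$ we have $q'\le2$ and $3(q'-1)\log(1/\varepsilon)\le\theta^2$. Using (A.4) and then (A.3), we conclude that

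$$
\int d_w^{\,q'}d\pi=\int b^{q'}p_w^{\,q'-1}d\pi_w\le C\int e^{C\theta^2n}\,d\pi_w
=C\exp\Big(\mu_w(\mathcal Y)\big(e^{C\theta^2}-1\big)\Big)\le C .
$$

This completes the proof. $\square$
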